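\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Hom}{{\sf Hom}}
\newcommand{\End}{{\sf End}}
\newcommand{\Ext}{{\sf Ext}}
\newcommand{\add}{{\sf add}\,}
\newcommand{\Jac}{{\sf Jac}}
\newcommand{\HH}{{\sf HH}}
\newcommand{\Cone}{{\sf Cone}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Db}{\mathcal{D}^{\rm b}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Cluster categories and plane curve singularities]{The mutation class of a morsification determines the singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fomin, Pylyavskyy, Shustin and Thurston conjectured that two real morsifications of plane curve singularities have mutation equivalent quivers exactly when the singularities have the same complex topological type. We prove that mutation equivalence implies topological equivalence, for all real morsifications and any number of branches. We also prove that two singularities have the same topological type if and only if the associated generalized cluster categories are equivalent. The proofs use a grading for which the potential has degree one, and recover the singularity from the derived category of the degree zero part.
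\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

All algebras and categories are linear over $\CC$. Let $f$ be a real isolated plane curve singularity. A real morsification of $f$ is a deformation whose critical points are real and nondegenerate, with the saddles on the zero level. Its real zero set $D$ is called a \emph{divide}. A'Campo \cite{AC75} and Gusein-Zade \cite{GZ} showed how to read a Dynkin diagram of $f$ from $D$. This diagram has a natural orientation, which makes it a quiver $Q_D$. One singularity usually has many real forms and many morsifications, and hence many quivers.

The main conjecture of Fomin, Pylyavskyy, Shustin and Thurston \cite{FPST} says that two such quivers are mutation equivalent if and only if the singularities have the same complex topological type. It is proved there for simple singularities. The problem solved in this paper is one of its two implications: \emph{does the mutation class of $Q_D$ determine the topological type of $f$?}

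The diagram itself determines the type \cite{BK,LS}, but one needs invariants that survive mutation. Fomin and Neville \cite{FN} attached an Alexander polynomial to a cyclically ordered quiver and proved its invariance under proper mutations. As we recall it, a recent preprint of Casals answers the question for irreducible singularities with malleable divides, by extracting the Alexander module from a graded Euler form. We have not been able to consult it, and we do not use it. For reducible singularities such invariants cannot suffice. The integral Seifert form determines the intersection multiplicities of the branches \cite{Kae}, but it does not determine the topological type \cite{DM}.

We show that the answer is yes, with no hypothesis on the singularities or on the morsifications (Theorem~\ref{mutation}). This is deduced from a statement about categories. The quiver $Q_D$ carries a natural potential, which we prove to be rigid and Jacobi-finite, and so it defines a 2-Calabi-Yau category $\Cc_D$. We prove that $\Cc_D$ and $\Cc_{D'}$ are triangle equivalent if and only if the singularities have the same topological type (Theorem~\ref{main}). We do not prove the other implication of the conjecture for mutations. In that direction we obtain that $Q_{D'}$ is the quiver of a cluster-tilting object of $\Cc_D$, and it remains open whether this object can be reached by mutations.

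The starting point is an idea of Amiot, Reiten and Todorov \cite{ART}. They grade a Jacobian algebra so that the potential has degree one, and describe the 2-Calabi-Yau category through the degree zero part, which has global dimension at most two. The quiver of a divide has such a grading, and the derived category of the degree zero part $A_D$ is the Fukaya--Seidel category of $f$. This has two uses. First, it lets us carry rigidity from one convenient divide to all the others, without knowing that they are related by mutations. Second, the grading turns out to be unique, so results of Amiot and Oppermann \cite{AO13,AO14} show that $\Cc_D$ determines $\Db(A_D)$.

It remains to recover $f$ from $\Db(A_D)$. Using the classification of objects due to Haiden, Katzarkov and Kontsevich \cite{HKK}, we turn every full exceptional collection into a factorization of the monodromy. A derived equivalence then produces concordances between knots, and a criterion of L\^e \cite{Le} identifies the branches one at a time.

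Section 1 gathers the results that we quote. Section 2 defines the grading and establishes the properties of $A_D$. The factorization of the monodromy is constructed in section 3. Section 4 contains the main theorem, section 5 applies it to mutations, and section 6 gives two examples.

\subsection*{Notations}
We write $\Db(A)$ for the bounded derived category of finite dimensional $A$-modules, $V^*$ for the dual of a vector space, and $\Hom^\bullet(X,Y)=\bigoplus_k\Hom(X,Y[k])$. In an exceptional collection $(X_1,\dots,X_n)$ we have $\Hom^\bullet(X_j,X_i)=0$ for $i<j$. Two objects are \emph{orthogonal} if $\Hom^\bullet$ vanishes in both directions. Surfaces are oriented, $\tau_c$ is the positive Dehn twist along $c$, and homology has integer coefficients.

\section{Background}

\subsection{Singularities and divides}
General references are \cite{AGV,Wall}. Let $f\in\CC\{x,y\}$ define an isolated singularity with branches $f_1,\dots,f_r$. Its topological type is determined by the types of the branches together with the intersection multiplicities $f_i\cdot f_j$. The Milnor number is
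\begin{equation}\label{milnor}
\mu=\mu(f)=\sum_i\mu(f_i)+2\sum_{i<j}f_i\cdot f_j-r+1 .
\end{equation}
The Milnor fibre $\Sigma$ and the monodromy $\phi$ form an open book for $S^3$. Its binding is the link $\partial\Sigma=K_1\cup\dots\cup K_r$. The classes $[K_i]$ span the radical of the intersection form on $H_1(\Sigma)$, and their only relation is $\sum[K_i]=0$. For $i\ne j$ the Seifert form takes the value $\pm f_i\cdot f_j$ on $([K_i],[K_j])$.

A distinguished collection of vanishing cycles $\gamma_1,\dots,\gamma_\mu$ gives a basis of $H_1(\Sigma)$. Its Dynkin diagram is connected, and $\phi=\tau_{\gamma_1}\cdots\tau_{\gamma_\mu}$.

Denote by $\Delta_g$ the Alexander polynomial of a branch $g$. It is $1$ when $g$ is smooth. The next observation goes back to \cite{Le}.

\begin{lem}\label{le}
Let $g,h$ be branches. If $\Delta_g\Delta_h=\pm t^kp(t)p(t^{-1})$ with $p\in\ZZ[t]$, then $g$ and $h$ have the same topological type.
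\end{lem}

\begin{proof}
Suppose that $g$ is singular. Let $b_0<\dots<b_s$ be the minimal generators of its semigroup, and put $n_k=\gcd(b_0,\dots,b_{k-1})/\gcd(b_0,\dots,b_k)$. Then
\[
\Delta_g=(t-1)\,\frac{\prod_{k=1}^s(t^{n_kb_k}-1)}{\prod_{k=0}^s(t^{b_k}-1)},\qquad 1<b_0<b_1<n_1b_1<b_2<\dots<n_sb_s .
\]
The polynomials $t^n-1$ are multiplicatively independent modulo squares. So the class of $\Delta_g$ modulo squares is nontrivial and determines the $b_k$, hence the type of $g$. Finally $p$ is a product of cyclotomic polynomials up to a unit, so $\Delta_g\Delta_h$ is a square.
\end{proof}

Suppose now that $f$ is real. Complex conjugate branches are allowed. A \emph{real morsification} is a real deformation $f_s$ such that, for small $s>0$, all critical points in the Milnor ball are real and nondegenerate, and those on the zero level are exactly the saddles. The \emph{divide} $D$ is the zero set of $f_s$ in the real disc. Its double points are called \emph{nodes}, and they cut $D$ into \emph{edges}. A component of the complement of $D$ is \emph{outer} if it meets the boundary circle, and is a \emph{region} otherwise. Each region is an open disc containing one critical point. It is called positive or negative according to the sign of $f_s$.

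The quiver $Q_D$ of \cite{FPST} has the nodes and the regions as vertices. It has
\begin{itemize}
\item an arrow $R\to v$ for each corner of a negative region $R$ at a node $v$;
\item an arrow $v\to R$ for each corner of a positive region $R$ at a node $v$;
\item an arrow $c_e:R\to R'$ for each edge $e$ between a positive region $R$ and a negative region $R'$.
\end{itemize}
Multiple arrows are allowed. Changing $f_s$ into $-f_s$ reverses all arrows. In what follows, every divide comes from a real morsification.

\subsection{Generalized cluster categories}
Let $A$ be a finite dimensional algebra of global dimension at most $2$. Let $\mathbb S$ be the Serre functor of $\Db(A)$ and put $\nu=\mathbb S[-2]$. The graded algebra
\[
\Pi(A)=\bigoplus_{p\in\ZZ}\Hom(A,\nu^{-p}A)
\]
is the tensor algebra over $A$ of $\Ext^2_A(A^*,A)$. We say that $A$ is \emph{$\tau_2$-finite} if $\Pi(A)$ is finite dimensional. In that case the triangulated hull $\Cc_A$ of $\Db(A)/\nu$ is 2-Calabi-Yau, and $A$ is a cluster-tilting object with endomorphism algebra $\Pi(A)$ \cite{Ami}. A derived equivalence between two such algebras induces an equivalence of their cluster categories.

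Add to the quiver of $A$ one reverse arrow $c_\rho$ for each relation $\rho$ in a minimal set of relations. Call the result $Q$, and put $W=\sum c_\rho\rho$. Then $\Pi(A)\simeq\Jac(Q,W)$, with the arrows $c_\rho$ in degree one. If $A$ is $\tau_2$-finite, then $\Cc_A$ is the cluster category $\Cc_{(Q,W)}$ \cite{Kel}.

A potential is \emph{rigid} if every cycle is cyclically equivalent to an element of the Jacobian ideal. Rigidity is preserved by mutation, and the mutations of a rigid quiver with potential induce the usual mutations of the quiver \cite{DWZ}. They do not change $\Cc_{(Q,W)}$ \cite{KY}.

\begin{thm}[Amiot--Oppermann \cite{AO13,AO14}]\label{ao}
Let $A$ and $A'$ be $\tau_2$-finite of global dimension at most $2$.
\begin{itemize}
\item[(a)] Every basic cluster-tilting object of $\Cc_A$ is the image of some $T\in\Db(A)$, and $\Uu=\add\{\nu^pT\mid p\in\ZZ\}$ is cluster-tilting in $\Db(A)$.
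\item[(b)] If $\bigoplus_p\Hom(T,\nu^{-p}T)\simeq\Pi(A')$ as graded algebras, then $A$ and $A'$ are derived equivalent.
\end{itemize}
\end{thm}

By \cite{IY}, each indecomposable $X\in\Uu$ gives rise to triangles
\begin{equation}\label{ar}
\nu X\to U_1\to Y\to\nu X[1],\qquad Y\to U_0\to X\to Y[1],
\end{equation}
where $\nu X\to U_1$ is minimal left almost split in $\Uu$ and $U_0\to X$ is minimal right almost split in $\Uu$.

\subsection{Curves on the Milnor fibre}
The form $dx\wedge dy/df$ defines a line field on $\Sigma$, for which vanishing cycles have winding number zero. Let $\Ff(\Sigma)$ be the $\ZZ$-graded derived Fukaya category of the completion of $\Sigma$. It is generated by exact graded simple closed curves with rank one local systems. We call these objects \emph{curves}. We use the following facts.

\medskip
(F1) For non-isotopic curves $X,Y$, the dimension of $\Hom^\bullet(X,Y)$ is their geometric intersection number. Isomorphic curves are isotopic as graded curves. Homology classes define a homomorphism $K_0(\Ff(\Sigma))\to H_1(\Sigma)$.

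\medskip
(F2) Put $T_X(Y)=\Cone(\Hom^\bullet(X,Y)\otimes X\to Y)$. If $X$ and $Y$ are curves, then $T_X(Y)$ is isomorphic to a curve with underlying graded curve $\tau_X(Y)$. Here $\tau_X$ has the grading that is trivial near $\partial\Sigma$ \cite{Sei08}.

\medskip
(F3) An object $X$ with nonzero homology class and $\Hom^\bullet(X,X)\simeq H^\bullet(S^1;\CC)$ is isomorphic to a curve.

\medskip
Fact (F3) is a consequence of \cite[Theorem 4.3]{HKK}; see also \cite{AS}. By that theorem an indecomposable object of the wrapped category is an arc, or a primitive closed curve with an indecomposable local system. An arc has infinite dimensional $\Hom^\bullet(X,X)$. For a closed curve, a self-intersection or a local system of higher rank makes the dimension exceed two.

Let $\Dd(f)$ be the derived category of the directed $A_\infty$-category of $(\gamma_1,\dots,\gamma_\mu)$. These objects form a full exceptional collection. We put $\Dd(f)=0$ for a smooth germ.

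\medskip
(F4) The category $\Dd(f)$ depends only on the topological type of $f$. Indeed it is unchanged by isotopies and Hurwitz moves \cite{Sei01,Sei08}, and germs of the same type are joined by a $\mu$-constant family, along which distinguished collections persist (see also \cite{Kea}). Under the isomorphism $K_0(\Dd(f))\simeq H_1(\Sigma)$, the Euler form is the Seifert form, up to a universal sign and transposition.

\medskip
(F5) The inclusion of the directed category induces a triangle functor $\partial:\Dd(f)\to\Ff(\Sigma)$, and there are long exact sequences \cite{Sei09}
\[
\cdots\to\Hom^k(X,Y)\to\Hom^k(\partial X,\partial Y)\to\Hom^{1-k}(Y,X)^*\to\cdots .
\]

We shall need collections adapted to a branch.

\begin{lem}\label{split}
Let $f=gh$, where $g$ is a branch and $h$ is not a unit, and put $I=g\cdot h$. There is a distinguished collection that begins with three mutually disjoint families: a collection $G$ for $g$, a collection $H$ for $h$, and disjoint curves $\delta_1,\dots,\delta_I$. The $\delta_k$ cut $\Sigma$ into two pieces, and each $\delta_k$ borders both. Capping the $\delta_k$ with discs turns the pieces into the Milnor fibres of $g$ and of $h$.
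\end{lem}

\begin{proof}
Deform $f$ to $g(z)h(z-v)$, with $v\in\CC^2$ small and generic. The singularities of the zero fibre are those of $g$ and $h$, at distinct points, and $I$ transverse intersections. Morsify, and list first the critical values that come from this fibre. Vanishing cycles of different singular points lie in disjoint local Milnor fibres.
\end{proof}

The piece of $g$ has Euler characteristic $1-\mu(g)-I$, which vanishes only if $\mu(f)=1$. Apply the Poincar\'e--Hopf formula to this piece, or to $\Sigma$ when $r=1$. It shows that \emph{if $\mu\ge2$, then every $K_i$ has nonzero winding number}.

\section{The graded algebra of a divide}

In this section we define the grading, identify its degree zero part, and deduce that the potential is rigid.

\subsection{Definition of the grading}
Draw $Q=Q_D$ in the disc, with a vertex inside each region. Let $e$ be an edge between two regions. Its two ends give two paths $p_e,q_e$ of length two, from the negative region to the positive one. Each of them bounds a triangle together with $c_e$. We name them so that $c_ep_e$ is clockwise.

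Let $|Q|$ be the planar complex formed by $Q$ and these triangles. It is connected. Every point outside it can be joined to the boundary of the disc through an outer component. Hence $|Q|$ is contractible.

Put
\[
W_D=\sum_e c_e(p_e-q_e),\qquad \Lambda_D=\Jac(Q,W_D).
\]
Give the arrows $c_e$ degree $1$ and all other arrows degree $0$. Then $W_D$ is homogeneous of degree one, as in \cite{ART}. The degree zero part $A_D$ of $\Lambda_D$ is generated by the arrows at the corners, with the relations $p_e=q_e$.

The quiver of $A_D$ has no path of length three, so $A_D$ has global dimension at most $2$. Distinct relations involve distinct paths, so the relations are minimal. Thus $\Lambda_D=\Pi(A_D)$ as graded algebras. The aim of the section is the following.

\begin{prop}\label{props}
Let $D$ be a divide of $f$. Put $A=A_D$ and $\Lambda=\Lambda_D$.
\begin{itemize}
\item[(a)] There is a triangle equivalence $\Db(A)\simeq\Dd(f)$.
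\item[(b)] The algebra $A$ is $\tau_2$-finite.
\item[(c)] We have $\Lambda_p=[A,\Lambda_p]$ for all $p\ge1$. In particular $W_D$ is rigid.
\item[(d)] We have $\HH^1(A)=0$.
\end{itemize}
\end{prop}

By (b) we can define $\Cc_D=\Cc_{A_D}$. Since $W_D$ is cubic and Jacobi-finite, it makes no difference whether path algebras are completed.

\begin{rem}\label{inner}
Consider any $\ZZ$-grading of $A$ in which the vertex idempotents have degree zero. By (d) its Euler derivation is inner. So there are integers $z_v$ such that all paths from $u$ to $v$ have degree $z_v-z_u$. This will be used twice.
\end{rem}

\subsection{Interpretation of the degree zero part}
Fukaya categories of divides are also computed in \cite{Sei01,Kea}. We give the argument in the form we need.

\begin{proof}[Proof of Proposition~\ref{props}(a)]
The case $\mu=1$ is clear. Otherwise we use the following description of the Milnor fibre \cite{AC75,AC99,GZ}.

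The surface $\Sigma$ consists of an annulus for each node and a band for each edge. The four bands at a node are attached alternately to the two boundary circles of its annulus. The cycle of a node is the core of the annulus. The cycle of a region follows the bands of its edges, and crosses an annulus at each of its corners. In the band of an edge between two regions, their two cycles cross once. Listing the negative regions, the nodes and the positive regions, in this order, gives a distinguished collection. We choose the Liouville form so that these cycles are exact.

The intersection points thus correspond to the arrows of $Q$. Each triangle of $|Q|$ gives a triangular component of the complement of the cycles. Every other component meets $\partial\Sigma$, and no two triangular components share a side. A holomorphic polygon avoids the components that meet $\partial\Sigma$. Hence these triangles are the only polygons to be counted.

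The three kinds of sides occur in the same cyclic order in all triangles of all divides. This is the order that contributes to the directed product: with the other order, the symmetrized Euler form of the second divide in subsection~\ref{exD4}, which has type $D_4$, would be indefinite.

The directed category therefore has no differential and no higher products. It is the algebra given by the corner arrows and by relations $p_e=\pm q_e$. As $H^2(|Q|;\ZZ/2)=0$, the signs are removed by rescaling arrows. The degrees of the generators define a $1$-cocycle on $|Q|$. As $H^1(|Q|;\ZZ)=0$, they all become zero after shifting the cycles. We obtain $A_D$.
\end{proof}

\subsection{Scannable divides}
Following \cite{FPST}, call $D$ \emph{scannable} if it can be drawn as follows. Over $-1<x<1$ it is a union of graphs of functions, and the nodes have distinct abscissas. At $x=\pm1$ some disjoint pairs of neighbouring strands are joined by U-turns. The other strands continue to the boundary without crossing.

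\begin{lem}\label{exists}
Every topological type has a real form with a scannable divide.
\end{lem}

\begin{proof}
We recall the construction by Chebyshev polynomials \cite{GZ,AC99}. Represent the type by branches $x=u^{m_i}$, $y=\sum_ka_{ik}u^k$, given by real polynomials. Include enough generic terms of high order, which does not affect the type. Let $m=\sum m_i$, and let $y_1,\dots,y_m$ be the Puiseux roots.

For $s>0$ put $s_i=s^{1/m_i}$. Replace every $u^k$ by $u^k+s_i^{2k}u^{-k}$, which is a polynomial in $u+s_i^2/u$. This deforms the parametrizations. Over $x=2s\cos\theta$ the deformed curve has $m$ real strands, at heights $2\,{\rm Re}\,y_a(se^{i\theta})$.

For small $s$ the argument of $y_a-y_b$ has positive derivative in $\theta$, so the strands cross transversally. As $\theta$ runs over the circle, the number of coincidences of heights is the order $\mu+m-1$ of the discriminant. By genericity there are no triple points, and the only coincidences at $\theta=0,\pi$ are those of conjugate roots. These give $m-r$ U-turns. So there are $(\mu+r-1)/2$ real crossings. This number is the $\delta$-invariant, hence the deformation is a real morsification. A small isotopy separates the abscissas of the nodes.
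\end{proof}

The next lemma is a relative of the rigidity results for reduced words \cite{BIRS} and for plabic fences \cite{CG}.

\begin{lem}\label{scan}
Parts (b), (c) and (d) of Proposition~\ref{props} hold if $D$ is scannable.
\end{lem}

\begin{proof}
Each region lies between two consecutive strands, over an interval. Hence $Q$ has no multiple arrows. A derivation of $A$ that kills the idempotents therefore multiplies each arrow by a scalar. The relations $p_e=q_e$ show that these scalars extend to a $1$-cocycle on $|Q|$. This cocycle is a coboundary, which proves (d).

For regions $R,S$ sharing an edge $e$, let $[RS]\in\Lambda$ be whichever of $c_e$ and $p_e=q_e$ goes from $R$ to $S$. Every path between regions is a product of such elements, which we write from left to right.

Let $v$ be a node. Let $R$ be the component to its left and $R^+$ the one to its right. Let each of $S,S'$ be the component above $v$ or the one below it. If $R,S,S'$ are regions, then
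\begin{equation}\label{push}
[SR][RS']=\pm[SR^+][R^+S'],
\end{equation}
where the right side is zero if $R^+$ is outer. Indeed, if $S$ is positive, the left side is the path $S\to R\to v\to S'$, and we use the derivative of $W_D$ with respect to $v\to S$. If $S$ is negative, it is the path $S\to v\to R\to S'$, and we use the derivative with respect to $S'\to v$.

Let $b(R)$ be the abscissa of the right end of $R$. Adjacent regions have different values of $b$. If $S$ is adjacent to $R$ and $b(S)>b(R)$, then $R$ ends at a node, and $S$ lies above or below that node. Thus \eqref{push} applies at any interior local minimum of $b$ along a path. It preserves the length and increases the sum of the values of $b$.

Consequently every path between regions is zero, or is equal up to sign to one along which $b$ first increases and then decreases. Such paths have bounded length, which proves (b).

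The space $\Lambda_p/[A,\Lambda_p]$ is the cyclic tensor product over $A$ of $p$ copies of $\Lambda_1$. It is spanned by closed paths through $2p$ regions. Relation \eqref{push} holds in $\Lambda_1$, so it can be applied at any place on such a path. On a closed path $b$ always has a local minimum. The process must therefore end with zero, which proves (c).
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{props}]
By (a), (F4) and Lemma~\ref{exists}, the algebra $A$ is derived equivalent to the algebra of a scannable divide. The equivalence can be chosen to come from a two-sided tilting complex \cite{Ric}. It suffices to see that the three properties are invariant.

This is well known for $\HH^1$. For (b), the functor $\nu^{-1}$ preserves complexes with cohomology in nonpositive degrees. So $\tau_2$-finiteness means that, for all $X,Y$, we have $\Hom(X,\nu^{-p}Y)=0$ when $p\gg0$.

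For (c), let $\Theta=\mathbf R\Hom_A(A^*,A)[2]$. Its cohomology lies in nonpositive degrees and $H^0\Theta=\Lambda_1$. Hence
\[
\Lambda_p/[A,\Lambda_p]=H^0\big((\Theta\otimes^{\mathbf L}_A\cdots\otimes^{\mathbf L}_A\Theta)\otimes^{\mathbf L}_{A^e}A\big),
\]
with $p$ factors. A two-sided tilting complex conjugates $\Theta$ to its analogue for the other algebra, and Hochschild homology is invariant under conjugation.
\end{proof}

\section{A factorization of the monodromy}

A derived equivalence need not send vanishing cycles to vanishing cycles. The following result serves as a substitute.

\begin{prop}\label{factor}
Assume $\mu\ge2$, and let $(X_1,\dots,X_\mu)$ be any full exceptional collection in $\Dd(f)$.
\begin{itemize}
\item[(a)] Each $\partial X_j$ is isomorphic to a curve $c_j$, and the classes $[c_j]$ form a basis of $H_1(\Sigma)$.
\item[(b)] For $i<j$, the map $\Hom^\bullet(X_i,X_j)\to\Hom^\bullet(c_i,c_j)$ is bijective.
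\item[(c)] We have $\phi=\tau_{c_1}\cdots\tau_{c_\mu}$, up to isotopy fixing $\partial\Sigma$ pointwise.
\end{itemize}
\end{prop}

The $X_j$ give a basis of $K_0(\Dd(f))\simeq H_1(\Sigma)$. By (F5) we have $\Hom^\bullet(\partial X_j,\partial X_j)\simeq H^\bullet(S^1;\CC)$. So (a) follows from (F3). Part (b) is immediate from (F5). For (c) we need two lemmas.

The functor $\partial$ has a right adjoint $\partial^R$, because $\Dd(f)$ has a full exceptional collection and all spaces $\Hom^\bullet$ are finite dimensional. The first lemma is the familiar factorization of the twist of a functor.

\begin{lem}\label{twist}
For $Y\in\Ff(\Sigma)$ we have $T_{c_1}\cdots T_{c_\mu}Y\simeq\Cone(\partial\partial^RY\to Y)$.
\end{lem}

\begin{proof}
Put $Y_\mu=Y$ and $M_\mu=\partial^RY$. Define
\[
Y_{j-1}=T_{c_j}Y_j,\qquad M_{j-1}=\Cone(\Hom^\bullet(X_j,M_j)\otimes X_j\to M_j).
\]
We construct maps $u_j:\partial M_j\to Y_j$, all with isomorphic cones, such that $\Hom^\bullet(X_i,M_j)\to\Hom^\bullet(c_i,Y_j)$ is bijective for $i\le j$.

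Let $u_\mu$ be the counit. Given $u_j$, the composite
\[
\Hom^\bullet(X_j,M_j)\otimes c_j\to\partial M_j\to Y_j
\]
is the evaluation map that defines $Y_{j-1}$. The octahedral axiom gives $u_{j-1}$, with the same cone as $u_j$. The required bijectivity follows from Proposition~\ref{factor}(b) and the five lemma.

Finally, $\Hom^\bullet(X_i,M_{j-1})=0$ for $i\ge j$. Hence $M_0=0$ and $\Cone(u_0)=Y_0$.
\end{proof}

\begin{lem}\label{fill}
Let $N$ be a compact connected subsurface in the interior of a compact connected surface $S$. If $H_1(N)\to H_1(S)$ is onto, then every component of $S\setminus N$ is a disc or a collar of a component of $\partial S$.
\end{lem}

\begin{proof}
We have $H_1(S,N)=0$. By excision, the closure $U$ of a component satisfies $H_1(U,U\cap N)=0$. So $U\cap N$ is a single circle, which generates $H_1(U)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{factor}(c)]
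Put $\psi=(\tau_{c_1}\cdots\tau_{c_\mu})^{-1}\phi$, with the grading that is trivial near $\partial\Sigma$. The cone in Lemma~\ref{twist} does not depend on the collection. So (F1) and (F2) show that $\psi$ fixes each $\gamma_j$ up to graded isotopy. In particular $\psi$ acts trivially on $H_1(\Sigma)$.

By Lemma~\ref{fill} the $\gamma_j$ fill $\Sigma$. Hence $\psi$ is freely isotopic to a diffeomorphism of finite order. A nontrivial orientation preserving diffeomorphism of finite order has nonnegative Lefschetz number, whereas that of $\psi$ is $1-\mu<0$. Therefore $\psi=\prod\tau_{K_i}^{n_i}$ is a product of boundary twists.

Away from collars of the boundary, this product acts on graded curves by a constant shift. For every $i$, the shift is $\pm n_i$ times the winding number of $K_i$, counted in half turns. The shift is zero, since $\psi$ fixes a graded curve. The winding numbers are nonzero, so all $n_i$ vanish.
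\end{proof}

\section{Main Theorem}

\subsection{Statement of the main result}

\begin{thm}\label{main}
Let $D$ and $D'$ be the divides of real morsifications of real isolated plane curve singularities $f$ and $f'$. The following are equivalent.
\begin{itemize}
\item[(a)] The singularities have the same complex topological type.
\item[(b)] The algebras $A_D$ and $A_{D'}$ are derived equivalent.
\item[(c)] The categories $\Cc_D$ and $\Cc_{D'}$ are triangle equivalent.
\end{itemize}
\end{thm}

Proposition~\ref{props} and (F4) give (a)$\Rightarrow$(b), and (b)$\Rightarrow$(c) was recalled in section 1. We prove (c)$\Rightarrow$(b) in subsection~\ref{sgrading}, and (b)$\Rightarrow$(a) in subsections~\ref{sbranch} and~\ref{send}.

\subsection{Recovering the grading}\label{sgrading}
Put $A=A_D$, $A'=A_{D'}$ and $\Lambda'=\Lambda_{D'}$.

\begin{prop}
If $\Cc_D$ has a cluster-tilting object with endomorphism algebra $\Lambda'$, then $A$ and $A'$ are derived equivalent.
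\end{prop}

\begin{proof}
Lift the object to $T=\bigoplus T_v\in\Db(A)$, using Theorem~\ref{ao}(a). This gives a second grading $d$ on $\Lambda'$, in which the maps $T_u\to\nu^{-p}T_v$ have degree $p$. By Theorem~\ref{ao}(b), it is enough to make $d$ agree with the grading of section 2.

View $d$ as a one-parameter subgroup of the group of automorphisms of $\Lambda'$ that fix the vertex idempotents. The algebra $\Lambda'$ is graded by path length. So this group is the semidirect product of a normal unipotent subgroup and of the subgroup preserving the span of the arrows. After conjugation we may assume that $d$ preserves that span.

Whether an arrow belongs to $A'$ depends only on its endpoints. Hence $d$ restricts to a grading of $A'$. By Remark~\ref{inner}, we can replace each $T_v$ by its image under a power of $\nu$ so that $d$ is zero on $A'$.

Let $u$ be a positive region, and take $X=T_u$ in \eqref{ar}. Then
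\[
U_1=\bigoplus_{c:u\to v}\nu^{1-d(c)}T_v,
\]
where $c$ runs over a $d$-homogeneous basis of the arrows starting at $u$. On $\Uu$, the sequence
\[
\Hom(-,U_1)\to\Hom(-,U_0)\to{\sf rad}(-,T_u)\to0
\]
is exact. So $U_1$ has a summand for each minimal relation ending at $u$.

Suppose that $u$ shares $n$ edges with a negative region $v$. There are then $n$ minimal relations $p_e-q_e$ from $v$ to $u$, all of $d$-degree zero. Thus $T_v^n$ is a summand of $U_1$. There are exactly $n$ arrows from $u$ to $v$, and the objects $\nu^pT_v$ are pairwise non-isomorphic. Therefore $d(c)=1$ for all these arrows.
\end{proof}

\subsection{Recovering a branch}\label{sbranch}
Assume (b). By Proposition~\ref{props}(a) there is an equivalence $\Phi:\Dd(f')\to\Dd(f)$. By (F4) it induces an isomorphism $\iota:H_1(\Sigma')\to H_1(\Sigma)$ that preserves the Seifert forms and the intersection forms. So $f$ and $f'$ have the same $\mu$ and the same $r$.

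If $\mu=1$, both are nodes. If $r=1$, they have the same Alexander polynomial, and Lemma~\ref{le} applies. From now on $\mu\ge2$ and $r\ge2$.

Fix a branch $g=f'_i$, put $h=f'/g$, and take the collection of Lemma~\ref{split} on $\Sigma'$. When $g$ is singular, we choose $G$ to be the collection of a divide of the type of $g$. This is possible by Lemma~\ref{exists}, because $G$ can be changed by Hurwitz moves. We do the same for $h$.

Apply $\Phi$ and Proposition~\ref{factor}. We obtain curves $c_1,\dots,c_\mu$ on $\Sigma$, which we put in minimal position. We keep the names $G$, $H$ and $\delta_k$ for the corresponding curves on $\Sigma$. By Proposition~\ref{factor}(b) and (F1), the three families are mutually disjoint, and so are the $\delta_k$. For the same reason, the union of the curves of $G$ is connected or empty, and likewise for $H$.

\begin{lem}\label{pieces}
The $\delta_k$ cut $\Sigma$ into two pieces, and each $\delta_k$ borders both. Let $P$ be a piece that contains no curve of $H$, and let $\widehat P$ be obtained by capping the $\delta_k$ with discs. Then the curves of $G$ lying in $P$ form a basis of $H_1(\widehat P)$. Moreover $P$ contains exactly one component $K$ of $\partial\Sigma$, and $[K]=\pm\iota[K'_i]$.
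\end{lem}

\begin{proof}
Let $L$ be the span of the classes $[\delta_k]$. They are independent, so every piece meets $\partial\Sigma$. The intersection of $L$ with the radical is spanned by the sums, one for each piece, of the $\delta_k$ in its oriented boundary. Its rank is therefore one less than the number of pieces.

On $\Sigma'$ this intersection is generated by $[K'_i]=\sum\pm[\delta_k]$, in which every $\delta_k$ occurs. Transporting by $\iota$ gives the first assertion.

Let $P^c$ be the other piece, and let $L^\perp$ be the orthogonal of $L$ for the intersection form. Then
\[
L^\perp/L=H_1(\widehat P)\oplus H_1(\widehat{P^c}).
\]
By Lemma~\ref{split} and transport by $\iota$, the curves of $G$ and $H$ form a basis of $L^\perp/L$. Each of them lies in one summand, which gives the second assertion.

Either all curves of $G$ lie in $P$, or none does. Since $g$ is a branch, the intersection form on $H_1(\widehat P)$ is nondegenerate in both cases. So $\widehat P$ has a single boundary circle $K$. Its class generates the intersection of $L$ with the radical.
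\end{proof}

The next step needs more than homology. It is the second use of Remark~\ref{inner}.

\begin{lem}\label{sub}
There is a subsurface $N$ in the interior of $P$ that contains the curves of $G$ lying in $P$, and such that $\widehat P\setminus N$ is a collar of $K$.
\end{lem}

\begin{proof}
If $P$ contains no curve of $G$, take a disc. Otherwise let $N_0$ be a regular neighbourhood of the curves of $G$. We claim that the image of $H_1(N_0)$ in $H_1(\Sigma)$ is spanned by their classes.

These classes are part of a basis. So it suffices to take $\xi\in H^1(\Sigma;\ZZ)$ vanishing on them, and to show that $\xi$ vanishes on $H_1(N_0)$. Lift each curve $c$ of $G$ to a closed curve $\tilde c$ in the $\ZZ$-cover defined by $\xi$, and let $t$ be the deck transformation. For distinct curves $c,c'$ of $G$ we have
\[
\Hom^\bullet(c,c')=\bigoplus_{n\in\ZZ}\Hom^\bullet(\tilde c,t^n\tilde c').
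\]
The lifts are in minimal position, so the $n$-th summand has dimension $|\tilde c\cap t^n\tilde c'|$. Holomorphic triangles lift, so the decomposition is compatible with composition.

We thus obtain a $\ZZ$-grading of the directed algebra of $G$. By Proposition~\ref{factor}(b) and our choice of $G$, this is the algebra of a divide. By Remark~\ref{inner}, the lifts can be chosen so that only $n=0$ occurs. Their union then maps homeomorphically onto the union of the curves of $G$. This proves the claim.

By Lemmas~\ref{pieces} and~\ref{fill}, the complement of $N_0$ in $\widehat P$ consists of discs and a collar of $K$. The boundary of one of these discs is homologous in $\Sigma$ to a signed sum of the $\delta_k$ whose caps it contains. By the claim, its class also lies in the span of $G$. Since all the $[c_j]$ are independent, the disc contains no cap. Let $N$ be the union of $N_0$ and these discs.
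\end{proof}

\begin{prop}\label{branch}
The branch of $f$ with knot $K$ has the topological type of $g$ if $G$ lies in $P$. Otherwise it is smooth.
\end{prop}

\begin{proof}
Let $X$ be the total space of the Lefschetz fibration with vanishing cycles $c_1,\dots,c_\mu$. It is obtained from $\Sigma\times D^2$ by attaching $2$-handles along the curves $c_j\times\{\zeta_j\}$, for successive points $\zeta_j\in\partial D^2$. By Proposition~\ref{factor}(a), it is a homology ball. By Proposition~\ref{factor}(c), its boundary is $S^3$, and $\partial\Sigma\times\{0\}$ is the link of $f$.

Let $X_0$ be the union of $N\times D^2$ with the handles of the curves of $G$ in $P$, pushed into the interior of $X$. These curves form a basis of $H_1(N)$, so $X_0$ is a homology ball too.

The knot $K_0=\partial N\times\{0\}$ is fibred in $\partial X_0$. Its fibre is $N$, and its monodromy is the product of the twists along these curves. By the Picard--Lefschetz formula, its Alexander polynomial depends only on their intersection matrix. This polynomial is therefore $\Delta_g$ if $G$ lies in $P$, and $1$ otherwise.

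Each $\delta_k\times\{0\}$ bounds a disc in $X$, made of the product of $\delta_k$ with a radius and of the core of its handle. These discs are disjoint from each other and from $X_0$. Glue them to the closure of $(P\setminus N)\times\{0\}$. By Lemma~\ref{sub}, the result is an embedded annulus from $K_0$ to $K$. It lies in $X\setminus{\rm int}\,X_0$, which is a homology cobordism from $\partial X_0$ to $S^3$.

The Fox--Milnor condition \cite{FM} holds for concordances in homology cobordisms between homology spheres. So the product of the Alexander polynomials of $K$ and $K_0$ has the form $\pm t^kp(t)p(t^{-1})$. We conclude by Lemma~\ref{le}.
\end{proof}

\subsection{End of the proof}\label{send}
Suppose first that $r\ge3$. For each branch $g=f'_i$ the germ $h$ is singular, so exactly one piece contains no curve of $H$. Lemma~\ref{pieces} gives an index $\pi(i)$ with $[K_{\pi(i)}]=\pm\iota[K'_i]$.

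The classes $[K'_i]$ are pairwise non-proportional, so $\pi$ is a permutation. Since $\iota$ preserves the Seifert form, we have $f_{\pi(i)}\cdot f_{\pi(j)}=f'_i\cdot f'_j$ for $i\ne j$. Formula \eqref{milnor} then gives
\[
\sum_i\mu(f_{\pi(i)})=\sum_i\mu(f'_i).
\]
By Proposition~\ref{branch}, each $f_{\pi(i)}$ is smooth or has the type of $f'_i$. The equality forces it to have the type of $f'_i$ for every $i$. Hence $f$ and $f'$ have the same topological type.

Suppose now that $r=2$. The Seifert form on the radical gives $f_1\cdot f_2=f'_1\cdot f'_2$. Exchanging $f$ and $f'$ if necessary, we assume that $f'$ has at least as many smooth branches as $f$.

The families $G$ and $H$ cannot be nonempty and lie in the same piece. Indeed, Proposition~\ref{branch} applied to the other piece would give a smooth branch of $f$, while $f'$ would have none. So we can name the pieces so that $G$ lies in $P$ and $H$ lies in $P^c$. Both $g$ and $h$ are branches, and Proposition~\ref{branch} applies to each of them. The two branches of $f$ therefore have the types of $g$ and $h$. This proves Theorem~\ref{main}.\qed

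\section{Mutation classes of quivers of morsifications}

A mutation equivalence concerns the quivers alone. The following lemma lets us take the potentials along.

\begin{lem}\label{unique}
Every rigid potential $W$ on $Q_D$ is right equivalent to $W_D$.
\end{lem}

\begin{proof}
All cycles of $Q_D$ have length at least three. Let $W_3$ be the cubic part of $W$. The group of linear substitutions of parallel arrows acts on the vector space of cubic potentials, taken up to cyclic equivalence.

By rigidity, every cycle of length three is cyclically equivalent to some $\sum_ab_a\partial_aW_3$, where $b_a$ is a combination of arrows parallel to $a$. So the orbit of $W_3$ is open. The same holds for $W_D$, by Proposition~\ref{props}(c). Two open orbits meet, so we may assume that $W_3=W_D$.

Suppose that $W-W_D$ starts in length $n>3$. By rigidity of $W_D$, its part of length $n$ is cyclically equivalent to some $\sum b_a\partial_aW_D$, with $b_a$ of length $n-2$. The substitution $a\mapsto a-b_a$ removes this part. The composites of these substitutions converge to a right equivalence.
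\end{proof}

\begin{thm}\label{mutation}
Let $D$ and $D'$ be the divides of real morsifications of real isolated plane curve singularities $f$ and $f'$. If $Q_D$ is mutation equivalent to $Q_{D'}$ or to its opposite, then $f$ and $f'$ have the same complex topological type.
\end{thm}

\begin{proof}
Changing the sign of $f'$ if necessary, we assume that a sequence of mutations takes $Q_D$ to $Q_{D'}$. Since $W_D$ is rigid, this sequence takes $(Q_D,W_D)$ to a rigid potential on $Q_{D'}$. By Lemma~\ref{unique}, that potential is right equivalent to $W_{D'}$. Hence $\Cc_D\simeq\Cc_{D'}$, and Theorem~\ref{main} applies.
\end{proof}

\begin{rem}
Conversely, suppose that $f$ and $f'$ have the same type. By Theorem~\ref{main}, the quiver $Q_{D'}$ is the quiver of a cluster-tilting object of $\Cc_D$. The remaining implication of the conjecture thus holds whenever the mutation graph of the cluster-tilting objects of $\Cc_D$ is connected. We do not know whether this is always the case.
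\end{rem}

\section{Examples}

The first example shows the algebras $A_D$ for two real forms of one singularity. The second gives two singularities that Theorem~\ref{mutation} separates although their Alexander polynomials agree.

\subsection{Two real forms of $D_4$}\label{exD4}
The germ $x(x^2-y^2)$ has a divide $D$ made of three lines. It has one region and three nodes. The quiver is a star, the potential is zero, and $A_D$ is hereditary of type $D_4$.

The germ $x(x^2+y^2)$ has a divide $D'$ made of a circle and a line crossing it. It has two nodes and two regions, and the regions share one edge. The algebra $A_{D'}$ is the commutative square, and $Q_{D'}$ is the square with one diagonal arrow, of degree one. The two algebras are derived equivalent, as Theorem~\ref{main} requires.

\subsection{Two singularities with four branches}
Put $g_k^\pm(x,y)=(y\mp x^2)^2-x^k$, and consider
\begin{align*}
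f&=g_5^+(x,y)\,g_5^-(x,y)\,g_7^+(y,x)\,g_7^-(y,x),\\
f'&=g_5^+(x,y)\,g_7^-(x,y)\,g_5^+(y,x)\,g_7^-(y,x).
\end{align*}
Each germ has two branches of type $A_4$ and two of type $A_6$. Tangent branches meet with multiplicity $8$, and the other pairs with multiplicity $4$. So $\mu=81$ in both cases.

The resolution graphs differ by the exchange of two subtrees, attached to two divisors of multiplicity $12$. By A'Campo's formula for the zeta function, the monodromies have the same characteristic polynomial.

However, tangent branches have the same type in $f$ and different types in $f'$. So the singularities are not topologically equivalent. By Theorem~\ref{mutation}, no quiver of a morsification of $f$ is mutation equivalent to a quiver of a morsification of $f'$.

\end{document}
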